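\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Csc}{C_{\rm sc}}
\newcommand{\Cnc}{C_{\rm nc}}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{The Capacity of the Gel'fand--Pinsker MAC\\ Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-user discrete memoryless multiple access channel governed by a single i.i.d.\ state sequence. Encoder~1 knows this sequence non-causally, and Encoder~2 knows it strictly causally, causally or non-causally. If Encoder~2 is strictly causal and has no individual message, the capacity region is known in single-letter form. We prove that when each encoder has an individual message, no algorithm can compute the sum capacity to within any additive constant. This holds for all three kinds of knowledge at Encoder~2, and in particular for the classical model in which both encoders see the entire state. Hence every computable inner bound, whether based on Gel'fand--Pinsker binning, Wyner--Ziv compression, noisy network coding or algebraic codes, is loose by an unbounded amount, and so is every computable outer bound. The proof shows that a common state can be made to behave like two private states, and that on suitable channels a code is optimal only if both encoders copy state symbols along the same permutations of time. The existence of such permutations is undecidable by the work that refuted the Aldous--Lyons conjecture.
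\end{abstract}

\section{Introduction}

Gel'fand and Pinsker determined the capacity of a channel whose state is known in advance to the encoder \cite{GP80}. The corresponding problem with two encoders has been solved only in special cases. For additive Gaussian interference known to both encoders, the interference costs nothing \cite{GP84,KSS04}. For general channels with independent messages, bounds and special cases appear in \cite{CS05,KL08}. Philosof and Zamir showed that linear codes can beat random binning when the two encoders know different states \cite{PZ09}. Lapidoth and Steinberg \cite{LS10} and Li, Simeone and Yener \cite{LSY10} showed that even past states are useful, since they can be described to the decoder.

The general capacity theorems concern degraded message sets. Somekh-Baruch, Shamai and Verd\'u treated one non-causal encoder that knows both messages, together with an uninformed encoder \cite{SSV08}. Zaidi, Piantanida and Shamai let the second encoder observe the state strictly causally \cite{ZPS12,ZPS12b}. They obtained a single-letter region with bounded auxiliary alphabets, and proved that it is achieved both by noisy network coding and by Wyner--Ziv binning. One would like to know whether these techniques, or any others, give the capacity once the second encoder has a message of its own.

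In this paper we show that no computable characterization exists in that case, even an approximate one. One family of channels proves this whether Encoder~2 is strictly causal, causal or non-causal.

Uncomputability has recently been established for other memoryless networks. Wydaeghe \cite{W26} proves it for Gaussian networks with many nodes, and reports results of Peng and others for the relay channel and for two-user interference channels. These models have relays or several receivers. Ours has one hop and one receiver, and its two encoders may have identical and complete knowledge of the state. As in \cite{W26}, the undecidability comes ultimately from interactive proofs; we use the version for permutations due to Bowen, Chapman, Lubotzky and Vidick \cite{BCLV,BCV}. Our result is compatible with single-letter formulas whose auxiliary alphabets are unbounded, such as that of \cite{SS26} for the broadcast channel.

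\section{System Model and Definitions}

A channel consists of finite alphabets, a state law $Q_S$ and a transition law $W_{Y|X_1,X_2,S}$, all probabilities being rational. The states are i.i.d.\ and the channel is memoryless. The messages $M_1,M_2$ are uniform and independent of each other and of the states. The decoder sees only $Y^n$. Logarithms are natural.

\begin{definition}
A code of length $n$ consists of an encoder $X_1^n=\phi_1(M_1,S^n)$, encoders $X_{2,i}=\phi_{2,i}(M_2,S^{k(i)})$ for $i=1,\dots,n$, and a decoder that estimates $(M_1,M_2)$ from $Y^n$. Encoder~2 is \emph{strictly causal} if $k(i)=i-1$, \emph{causal} if $k(i)=i$, and \emph{non-causal} if $k(i)=n$.
\end{definition}

The sum capacity is the supremum of $R_1+R_2$ over the rate pairs achievable with vanishing average error probability. We denote it in the three cases by $\Csc\le C_{\rm c}\le\Cnc$.

For a random array $B$ with values in a finite set $\mc B$, its \emph{deficit} given $Z$ is
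\[
\Delta(B|Z)=\log|\mc B|-H(B|Z).
\]

\section{Discrete Memoryless Case}

\subsection{The Sum Capacity Cannot Be Approximated}

\begin{theorem}\label{main}
Let $E$ be any constant. There is no algorithm that, given a channel, always returns a rational number in the interval $[\Csc-E,\ \Cnc+E]$. In particular, none of $\Csc$, $C_{\rm c}$, $\Cnc$ can be computed to within $E$.
\end{theorem}

\begin{corollary}
In each of the three models, consider an inner or outer bound on the capacity region whose largest sum rate can be computed from the channel. Its distance from the sum capacity is unbounded over channels.
\end{corollary}

The corollary is immediate. It covers the usual mutual-information bounds with computable cardinality limits, as in \cite{ZPS12}. It also covers their extensions to any number of letters that is computable from the channel. The theorem is about algorithms for the whole class of channels; we do not exhibit a single channel whose capacity is a noncomputable number.

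\begin{proposition}\label{red}
From a Turing machine one can compute a list of channels, each with a computable threshold $c$, such that:
\begin{enumerate}
\item if the machine halts, then $\Csc\ge c$ for every channel on the list;
\item if it does not halt, then $\Cnc<c$ for some channel on the list.
\end{enumerate}
\end{proposition}

\textbf{Proof of Theorem~\ref{main}:} We may take $E$ to be an integer. Consider $r$ independent parallel copies of a channel. Their strictly causal sum capacity is at least $r\Csc$. Their non-causal sum capacity is at most $r\Cnc$, because a non-causal code for the copies is a code of $r$ times the length for the original channel.

Suppose the algorithm exists. Given a machine, search over the channels on its list and over $r$ for a case in which the output on $r$ copies is smaller than $rc-E$. A strict inequality between computable numbers, if true, is verified in finite time. By Proposition~\ref{red}, the search succeeds exactly when the machine does not halt. Running it alongside the machine decides the halting problem, which is impossible. \qed

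\begin{remark}
The channel is built from \emph{links}. In a link, Encoder~1 knows an array $U$ and chooses $V$, while Encoder~2 knows an array $B$ and chooses $D$. The decoder receives noisy versions of
\[
A=V+B,\qquad F=U+D .
\]
Each encoder thus knows only the interference that the other one faces, and neither sum can be made less random. The encoders can, however, make the sums dependent. If $V(i)=U(\pi i)$ and $D(\pi i)=B(i)$ for a permutation $\pi$ of time, then $F$ is a permuted copy of $A$. This is an alignment in the spirit of K\"orner and Marton \cite{KM79}. We choose the noise so that nothing else is optimal, and we couple the links so that their permutations must satisfy given equations.
\end{remark}

The rest of the paper proves Proposition~\ref{red}.

\subsection{From Halting to Equations Between Permutations}

A \emph{subgroup test} is given by a finite set $\mc W$ of words in a finitely generated free group and a family $\mc D$ of subsets of $\mc W$. In an action of the group on a finite set, a point $x$ \emph{passes} if $\{w\in\mc W: wx=x\}\in\mc D$. The \emph{value} of the test is the supremum, over finite actions, of the fraction of points that pass.

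\begin{theorem}[\cite{BCLV,BCV}]\label{al}
There is an algorithm that maps each Turing machine to a subgroup test whose value is $1$ if and only if the machine halts.
\end{theorem}

In \cite{BCLV} the value is called the sofic value, and a test draws one of finitely many such conditions at random. Taking the conjunction of those of positive probability does not affect whether the value is $1$. We assume $\mc D\neq\emptyset$; otherwise we substitute a fixed test of value $0$ with this property.

Let $\Omega=\{1,\dots,n\}\times\{0,1\}$ and $N=2n$. The elements of $\Omega$ are \emph{cells}, and the first coordinate of a cell is its \emph{time}. Let $J$ exchange the two cells of each time.

A \emph{system} consists of finitely many generators $s$, finitely many equations $e\colon u_e=v_e$ between words in the generators and $J$ (without inverses), and a monotone Boolean function $\Phi$ with one argument per equation. An \emph{assignment} chooses $n$ and a permutation $\pi_s$ of $\Omega$ for each generator. A cell $i$ is \emph{good} if $\Phi$ is true on the truth values of the statements $u_ei=v_ei$.

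\begin{lemma}\label{sys}
From a Turing machine one can compute a system in which each word contains a generator, no generator occurs twice in an equation, and $\Phi$ is true when all its arguments are, such that the following hold.
\begin{itemize}
\item[(a)] If the machine halts, then for every $\gamma>0$ there is an assignment in which all but $\gamma N$ cells are good and are sent to a later time by every $\pi_s$.
\item[(b)] If there are assignments whose fraction of good cells tends to $1$, then the machine halts.
\end{itemize}
\end{lemma}

\textbf{Proof:} Start from the test of Theorem~\ref{al}. To \emph{require} an equation means to make it a conjunct of $\Phi$. We use repeatedly that changing permutations on a vanishing fraction of cells changes the action of a fixed word on a vanishing fraction of cells.

\underline{\textit{Step (a):}} Replace each $s^{-1}$ by a new generator $\bar s$ and require $s\bar s=1$. For each $w\in\mc W$ add generators $\rho_{w,1},\rho_{w,2},\rho_{w,3}$. Let $\Phi$ further assert that, for some $D\in\mc D$, we have $w=1$ for every $w\in D$, and for every $w\notin D$ one of the three equations $\rho_{w,r}w=J\rho_{w,r}$ holds.

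Since $J$ has no fixed point, $\rho_{w,r}wi=J\rho_{w,r}i$ implies $wi\ne i$. So assignments with almost all cells good give value $1$. Conversely, take a finite action, double it, and identify the underlying set with some $\Omega$. The pairs $\{i,wi\}$ with $wi\neq i$ are covered by three matchings. Let $\rho_{w,r}$ map the pairs of the $r$th matching to pairs exchanged by $J$. Then every point that passes is good.

\underline{\textit{Step (b):}} Add a generator $t$, and require that it commute with $J$ and with every generator. Multiply both sides of each old equation by powers of $t$ so that they contain the same positive number of generators.

If almost all cells are good for the new system, then $t$ almost commutes with everything, and the permutations $\pi_s\pi_t^{-1}$ make almost all cells good for the old one. Conversely, place $b$ copies of an old assignment one after another in time. Let $t$ shift cyclically to the next copy, and follow each old $\pi_s$ by this shift. Good cells stay good, and every generator sends all cells outside the last copy to a later time. Take $b$ large.

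\underline{\textit{Step (c):}} Replace each occurrence of a generator $s$ by a generator $s'$ of its own, and require $s'=s$. \qed

\subsection{The Channel}

Fix the system of Lemma~\ref{sys}. Choose primes $p_e$, one per equation, and $q_s$, one per generator, all distinct. A \emph{link} is a pair $\alpha=(e,s)$ such that $s$ occurs in $e$. Its group is $G_\alpha=\Z_{p_e}\times\Z_{q_s}$. These groups are cyclic, and $|G_\alpha|$ divides $|G_\beta|$ only if $\alpha=\beta$.

The list in Proposition~\ref{red} is indexed by an integer $\kappa\ge2$ and rational numbers $\epsilon,\eta_\alpha\in(0,1]$. One channel use serves the two cells of one time, so $n$ uses produce arrays indexed by $\Omega$.

\textbf{State:} The state consists of two tables, each with $\kappa$ entries. All entries are independent and uniform. An entry of the first table gives, for both cells $i$, the \emph{roots} $R_e(i)\in\Z_{p_e}$ and $T_s(i)\in\Z_{q_s}$ for all $e$ and $s$. An entry of the second gives the \emph{pads} $B_\alpha(i)\in G_\alpha$ for all $\alpha$. The input of Encoder~$k$ includes an index $K_k\in\{1,\dots,\kappa\}$, which selects the entry of table $k$ that is in force.

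\textbf{Inputs:} Besides its index, Encoder~2 sends $D_\alpha(i)\in G_\alpha$ for every link. Encoder~1 sends $V'_\alpha(i)\in\Z_{p_e}$ for every link and $\hat T_s(i)\in\Z_{q_s}$ for every generator. For $\alpha=(e,s)$ put
\[
V_\alpha(i)=\big(V'_\alpha(i),\hat T_s(i)\big).
\]
For each side $w=z_1\cdots z_\ell$ of an equation $e$, define arrays $C_0,\dots,C_\ell$ as follows. Let $C_0=R_e$. If $z_k=J$, let $C_k(i)=C_{k-1}(Ji)$. If $z_k=s$, let $C_k=V'_\alpha$ with $\alpha=(e,s)$, and define the \emph{source} of this link by
\[
U_\alpha(i)=\big(C_{k-1}(i),T_s(i)\big).
\]
Write $C_e^w=C_\ell$. Its values are input symbols of the same channel use, because $w$ contains a generator. The alphabet of Encoder~1 is restricted to inputs for which, at both cells,
\begin{equation}\label{con}
\Phi\Big(\big(C_e^{u_e}(i)=C_e^{v_e}(i)\big)_e\Big)\ \text{ is true.}
\end{equation}
The all-zero choice is allowed.

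\textbf{Output:} Put
\[
A_\alpha(i)=V_\alpha(i)+B_\alpha(i),\qquad F_\alpha(i)=U_\alpha(i)+D_\alpha(i).
\]
The decoder receives $K_1$ and $K_2$ without noise. It receives each $A_\alpha(i)$ with probability $1/3$, and an erasure otherwise. It also receives $\tilde F_\alpha(i)$, which is $F_\alpha(i)$ with probability $\epsilon\eta_\alpha$ and a fresh uniform element of $G_\alpha$ otherwise. All these noises are independent.

Let $c_\alpha$ be the capacity of the symmetric channel from $F_\alpha(i)$ to $\tilde F_\alpha(i)$. The threshold is
\begin{equation}\label{thr}
c=2\log\kappa+\tfrac23\sum_\alpha c_\alpha .
\end{equation}

\subsection{Copying Achieves the Threshold}

\textbf{Proof of Achievability (part 1 of Proposition~\ref{red}):} Take an assignment as in Lemma~\ref{sys}(a). We treat its $n$ channel uses as one use of a new multiple access channel without state information.

\textbf{Codebook Generation:} An input letter of the new channel is $K_1^n$ for Encoder~1. For Encoder~2 it is $K_2^n$ together with symbols $E_\alpha(j)\in G_\alpha$, $j\in\Omega$. The codebooks are drawn uniformly from these letters.

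\textbf{Encoding:} Encoder~1 knows all roots of the block. It computes $V_\alpha(i)=U_\alpha(\pi_si)$ recursively along each word. This is consistent, with $\hat T_s(i)=T_s(\pi_si)$, and it gives $C_e^w(i)=R_e(wi)$. By monotonicity, \eqref{con} holds at every good cell. Encoder~1 sends these values at times when both cells are good, and zeros at other times.

At the cell $j=\pi_si$, Encoder~2 sends $D_\alpha(j)=E_\alpha(j)+B_\alpha(i)$ if $i$ is earlier than $j$, and $D_\alpha(j)=E_\alpha(j)$ otherwise. This uses only past states.

\textbf{Decoding:} For all but $O(\gamma N)$ cells $j=\pi_si$,
\[
F_\alpha(j)=A_\alpha(i)+E_\alpha(j).
\]
When $A_\alpha(i)$ is not erased, the decoder subtracts it from $\tilde F_\alpha(j)$ and sees $E_\alpha(j)$ through the symmetric channel. The input symbols are independent, so the mutual information between the two input letters and the output block is at least
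\[
2n\log\kappa+(1-O(\gamma))\,\tfrac N3\sum_\alpha c_\alpha .
\]
By the coding theorem for the multiple access channel, this is an achievable sum rate per block. Letting $\gamma\to0$ gives $\Csc\ge c$. \qed

\subsection{A Common State Can Be Made Private}

We now let both encoders be non-causal. Each of them sees both tables, but not the index chosen by the other. The next lemma shows that this hides the selected entries, even if the indices depend on the state. It is a version of the sampling lemma of Nisan and Zuckerman \cite{NZ96} in which the sampler may look at the data.

\begin{lemma}\label{table}
Fix $a,g,\delta>0$ and an alphabet for the entries. The following holds for all sufficiently large $\kappa$ and all $n$. Let $S$ contain $n$ tables of $\kappa$ independent uniform entries, and possibly other independent data. Let $M$ be independent of $(S,G)$, where $I(G;S)\le gn$. Let $K\in\{1,\dots,\kappa\}^n$ be a function of $(M,S)$ with $H(K|S)\ge n(\log\kappa-a)$. Then the selected entries $S[K]$ satisfy
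\[
\Delta(S[K]\,|\,M,K,G)\le H(K|M)+\delta n .
\]
\end{lemma}

\textbf{Proof:} Let $b$ be the entropy of one entry. Draw $m$ independent copies of $M$, with the same $(S,G)$. If a law on $\kappa$ points has largest mass $\lambda$, its entropy is at most $1+(1-\lambda)\log\kappa$. Hence two copies select the same entry in a given table with probability at most $(a+1)/\log\kappa$, on average over the tables. The expected number of distinct entries selected is therefore at least $nm(1-m(a+1)/\log\kappa)$.

The copies of $(M,K,S[K])$ reveal all these entries. So their information about $S$, together with $G$, is at least $b$ times this number. The same information is at most
\[
gn+m\big[H(K|M)+H(S[K]\,|\,M,K,G)\big].
\]
Thus $\Delta(S[K]|M,K,G)\le H(K|M)+gn/m+nbm(a+1)/\log\kappa$. Choose first $m$ and then $\kappa$ large. \qed

\begin{definition}
A \emph{configuration} consists of an integer $n$ and finite random variables $(\omega_1,\omega_2,Z)$. Here $\omega_1$ comprises root arrays $(R,T)$ and arrays $V$ satisfying \eqref{con}, and $\omega_2$ comprises arrays $B$ and $D$. Its \emph{defect} is
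\[
\tfrac1N\big[I(\omega_1;\omega_2|Z)+\Delta(R,T|Z)+\Delta(B|Z)\big].
\]
Let $\mc I$ be an independent random set that contains each position $(\beta,i)$ of the array $A$ with probability $1/3$, independently. Let $Q_{\alpha,j}$ be the law of $F_\alpha(j)$ given $(\mc I,A_{\mc I},Z)$, and let $\mathbf u$ be the uniform law. The \emph{score} of link $\alpha$ is
\begin{equation}\label{score}
\nu_\alpha=\frac1N\sum_{j\in\Omega}\frac{\E\|Q_{\alpha,j}-\mathbf u\|_2^2}{1-1/|G_\alpha|}\in[0,1].
\end{equation}
\end{definition}

Put $w_\alpha=\eta_\alpha^2(|G_\alpha|-1)$. Constants implied by $O(\cdot)$ depend only on the system.

\begin{lemma}\label{conf}
For all $\epsilon$ and $(\eta_\alpha)$ there is a $\kappa$ with the following property. If $\Cnc\ge c$, then some configuration has defect $O(\epsilon^2)$ and
\[
\sum_\alpha w_\alpha\big(\nu_\alpha-\tfrac13\big)\ge-O(\epsilon).
\]
\end{lemma}

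\textbf{Proof:} By Fano's inequality there is a code with $I(M;Y^n)\ge n(c-\epsilon^3)$, where $M=(M_1,M_2)$. Let $K=(K_1^n,K_2^n)$ and $h=H(K|M)$. Let $\omega_1,\omega_2$ be the selected entries and the remaining inputs of the two encoders, and let $\Theta_k=(M_k,K_k^n,\omega_k)$.

\underline{\textit{Step (a):}} We have $I(M;Y^n)\le H(K)-h+O(n)$ and $c\ge2\log\kappa$. Hence $h=O(n)$ and $H(K)\ge2n\log\kappa-O(n)$. Since $H(K_k^n|M_k)\le h$, it follows that
\begin{gather*}
H(K_k^n|S^n)\ge I(K_k^n;M_k)\ge n\log\kappa-O(n),\\
I(\Theta_k;S^n)\le H(K_k^n|M_k)+H(\omega_k)=O(n).
\end{gather*}

\underline{\textit{Step (b):}} The encoders may still use the state as common randomness. We remove this dependence by conditioning, as in the wringing method \cite{A82}. Run Encoder~1 on the same state with $L$ fresh messages, obtaining $\Theta_1^{(1)},\dots,\Theta_1^{(L)}$. Their total information about $\Theta_2$ is at most $I(S^n;\Theta_2)=O(n)$. Take $L$ of order $\epsilon^{-3}$. By the chain rule there is an $l<L$ for which $G=(\Theta_1^{(1)},\dots,\Theta_1^{(l)})$ satisfies $I(\Theta_1;\Theta_2|G)\le\epsilon^3n$. With $\Xi=(M,K,G)$,
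\begin{equation}\label{e1}
I(\omega_1;\omega_2|\Xi)\le\epsilon^3n .
\end{equation}
Copies are conditionally independent given $S^n$, so $I(G,\Theta_k;S^n)=O(Ln)$. Apply Lemma~\ref{table} to $M_2$ with side information $(G,\Theta_1)$, and to $M_1$ with side information $(G,\Theta_2)$. For $\kappa$ large enough,
\begin{equation}\label{e2}
\Delta(B|\Xi,\omega_1)\le h+\epsilon^3n,\qquad \Delta(R,T|\Xi)\le h+\epsilon^3n .
\end{equation}

\underline{\textit{Step (c):}} Let $\tilde F'$ be a second noisy version of $F$, with independent noise, and put $Z=(\Xi,\tilde F')$. Let $\mc I$ be the set of unerased positions. The chain rule gives $H(A_{\mc I}|\mc I,\Xi)\ge\frac13H(A|\Xi)$ and
\[
H(\tilde F|\mc I,A_{\mc I},\Xi)\ge\sum_{\alpha,j}H(\tilde F_\alpha(j)|\mc I,A_{\mc I},Z).
\]
In the last bound we replaced the earlier symbols of $\tilde F$ by those of $\tilde F'$, and then conditioned on all of $\tilde F'$.

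If $F_\alpha(j)$ has law $Q$, then $\tilde F_\alpha(j)$ has law $\mathbf u+\epsilon\eta_\alpha(Q-\mathbf u)$. The entropy of this law is
\[
\log|G_\alpha|-\tfrac12\epsilon^2\eta_\alpha^2|G_\alpha|\,\|Q-\mathbf u\|_2^2+O(\epsilon^3).
\]
In particular $c_\alpha=\epsilon^2w_\alpha/2+O(\epsilon^3)$. Bounding the unconditional output entropies by their maxima, we obtain
\begin{align*}
I(M;Y^n)\le{}&2n\log\kappa-h+\tfrac13\Delta(A|\Xi)\\
&+n\epsilon^2\sum_\alpha w_\alpha\nu_\alpha+O(\epsilon^3n).
\end{align*}
Now $\Delta(A|\Xi)\le\Delta(B|\Xi,\omega_1)$. Using \eqref{e2} and \eqref{thr},
\[
\tfrac23h\le n\epsilon^2\sum_\alpha w_\alpha(\nu_\alpha-\tfrac13)+O(\epsilon^3n).
\]
This proves the inequality for the scores, and also $h=O(\epsilon^2n)$. Finally, $I(\tilde F';\omega_1,\omega_2|\Xi)=O(\epsilon^2n)$. With \eqref{e1} and \eqref{e2}, this bounds the defect. \qed

\subsection{Only Copying Is Optimal}

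From here on we work along sequences of configurations. A quantity is $o(N)$ if its ratio to $N$ tends to zero along the sequence. An array is \emph{flat given $Z$} if its deficit given $Z$ is $o(N)$. It then stays flat given $(Z,Z')$ whenever its information with $Z'$, given $Z$, is $o(N)$.

A statement holds \emph{for most $j$} if its probability tends to $1$ when $j$ is uniform on $\Omega$ and independent of everything else. All arrays have $O(N)$ positions and bounded alphabets.

A random family of positions $(\sigma_j)_{j\in\Omega}$ is \emph{spread} if
\[
\lim_{m\to\infty}\limsup\Pr\big[\,|\{j':\sigma_{j'}=\sigma_j\}|>m\,\big]=0 .
\]

\begin{lemma}\label{samp}
Let $B$ be flat given $Z$, and let $\sigma^1,\dots,\sigma^k$ be a fixed number of spread families determined by $Z$. For most $j$, the law given $Z$ of the entries of $B$ on the set $\{\sigma^1_j,\dots,\sigma^k_j\}$ is within $o(1)$ of uniform in total variation.
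\end{lemma}

\textbf{Proof:} Fix $m$, and discard those $j$ for which some $\sigma^r_j$ is taken more than $m$ times in its family. Each remaining set meets fewer than $k^2m$ others, so the sets fall into $k^2m$ classes of disjoint sets. Within a class, the deficits add up to at most the deficit of $B$. Apply Pinsker's inequality and let $m\to\infty$. \qed

The next lemma is the core of the converse.

\begin{lemma}\label{rigid}
Let $A$ and $F=(F(j))_{j\in\Omega}$ be arrays, each flat given $Z$, where $F$ has an alphabet of size $q\ge2$. Define $\nu$ as in \eqref{score}. Then $\limsup\nu\le1/3$.

If $\nu\to1/3$, there is a variable $Z'$, generated from $(A,Z)$ and fresh randomness, with $I(A;Z'|Z)=o(N)$ and the following property. The pair $(Z,Z')$ determines a spread family $(\sigma_j)$ and functions $\varphi_j$ such that
\[
F(j)=\varphi_j\big(A(\sigma_j)\big)\quad\text{for most }j .
\]
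\end{lemma}

\textbf{Proof:} Let $\Pi=(I_1,I_2,I_3)$ be an independent uniformly random partition of the positions of $A$. Let $Q_j(I)$ be the law of $F(j)$ given $(I,A_I,Z)$. Put $m_t=Q_j(I_t)-\mathbf u$ and $x=\delta_{F(j)}-\mathbf u$, where $\delta_y$ is the point mass at $y$. Expectations include the uniform choice of $j$. Flatness of $A$ gives
\begin{equation}\label{ind}
I(A_{I_t};A_{I_t^c}|\Pi,Z)=o(N).
\end{equation}

\underline{\textit{Step (a): The upper bound.}} Draw $F'$ from the law of $F$ given $(I_3,A_{I_3},Z)$, with fresh randomness. It is flat given $(\Pi,Z)$. By \eqref{ind} it is also flat given $(\Pi,A_{I_3^c},Z)$. Under this conditioning the law of $F'(j)$ is the conditional mean of $Q_j(I_3)$. Hence
\begin{equation}\label{orth}
\E\big\|\E[m_3\,|\,j,m_1,m_2]\big\|_2\to0,
\end{equation}
and likewise for the other indices. Since $\E\langle x,m_t\rangle=\E\|m_t\|_2^2$,
\[
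\E\|x-m_1-m_2-m_3\|_2^2=(1-1/q)(1-3\nu)+o(1).
\]
This proves $\limsup\nu\le1/3$. From now on assume $\nu\to1/3$.

\underline{\textit{Step (b): Exactly one part determines $F(j)$.}} Take any subsequential limit of the law of $(x,m_1,m_2,m_3)$. In the limit, $x=m_1+m_2+m_3$ and $\E[m_3|m_1,m_2]=0$. Thus $P=\mathbf u+m_1+m_2$ is the law of $F(j)$ given $(m_1,m_2)$, and
\[
\delta_{F(j)}-P+\mathbf u=\mathbf u+m_3\ge0
\]
coordinatewise. If $P$ is a point mass, then $m_3=0$. Otherwise every letter $y$ differs from $F(j)$ with positive conditional probability. This forces $P(y)\le1/q$ for all $y$, so $P=\mathbf u$ and $m_3=x$. By symmetry each $m_t$ is $0$ or $x$, and exactly one equals $x$.

Define $d_j(I)=y$ if $Q_j(I)(y)>0.9$, and $d_j(I)=\bot$ if there is no such $y$. For most $j$, exactly one of $d_j(I_1),d_j(I_2),d_j(I_3)$ differs from $\bot$, and it equals $F(j)$.

\underline{\textit{Step (c): A single position is responsible.}} Fix $(j,A,Z)$, and let $f(I)$ be the indicator of $d_j(I)\neq\bot$. Let $W_k$ be its Fourier weight at degree $k$ under the product measure of bias $1/3$. The events that a given position lies in $I_1$ and in $I_2$ have correlation $-1/2$. As in Kalai's proof of Arrow's theorem \cite{K02},
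\begin{multline*}
\E_\Pi\big(f(I_1)+f(I_2)+f(I_3)-1\big)^2\\
=(3\,\E f-1)^2+3\sum_{k\ge2}\big(1+2(-\tfrac12)^k\big)W_k .
\end{multline*}
The coefficients in the sum are at least $3/4$. So, in probability, $\E f\to1/3$ and $\sum_{k\geq2}W_k\to0$.

We use the Friedgut--Kalai--Naor theorem \cite{FKN02} in its biased form \cite{JOW15}. It states that, for a fixed bias, a Boolean function whose weight above degree one tends to zero is within $o(1)$ of a Boolean function of one coordinate, uniformly in the dimension. Since $\E f\to1/3$, this function must be the coordinate itself. We obtain positions $\tau_j(A)$, determined by $(A,Z)$, such that for most $j$
\begin{equation}\label{dict}
d_j(I)=\begin{cases}F(j),&\tau_j(A)\in I,\\ \bot,&\tau_j(A)\notin I.\end{cases}
\end{equation}
Here $I$ is an independent set of bias $1/3$.

\underline{\textit{Step (d): The family $\tau$ is spread.}} Let $\Gamma$ be any set of positions determined by $(A,Z)$ with $\E|\Gamma|=o(N)$. Then $H(\Gamma,A_\Gamma)=o(N)$, so Step (a) applies with $Z$ replaced by $(Z,\Gamma,A_\Gamma)$.

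Partition $\Gamma$ at random into $\Gamma_1,\Gamma_2,\Gamma_3$. Each set $(I\setminus\Gamma)\cup\Gamma_t$ has bias $1/3$ and is independent of $(A,F,Z)$. An observer who knows $(I,A_I,Z,\Gamma,A_\Gamma)$ can evaluate $d_j$ on all three sets. By \eqref{dict}, for most $j$ the observer finds $F(j)$ if $\tau_j\in I\cup\Gamma$, and gets $\bot$ three times otherwise. One minus the score is the least normalized mean square error in estimating $x$. The new score is therefore at least
\[
\tfrac13+\tfrac23\Pr[\tau_j\in\Gamma]-o(1).
\]
It is at most $\frac13+o(1)$, so $\Pr[\tau_j\in\Gamma]\to0$. For any sequence $m\to\infty$, the set of positions taken more than $m$ times has size at most $N/m$ and can serve as $\Gamma$. Hence $\tau$ is spread.

\underline{\textit{Step (e): The positions depend little on $A$.}} Resample twice, keeping $\Pi$ and $Z$. First draw $(A',F')$ from the law of $(A,F)$ given $A_{I_1}$. Then draw $A''$ from the law of $A$ given that $A_{I_1^c}=A'_{I_1^c}$. Each of $(A,Z)$, $(A',Z)$, $(A'',Z)$ has the same law and is independent of $\Pi$. By \eqref{ind} and data processing,
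\begin{equation}\label{small}
I(A;A'',\Pi|Z)=I(A;A''|\Pi,Z)=o(N).
\end{equation}
By \eqref{dict}, for most $j$ the event $\tau_j\in I_1$ can be read from $d_j(I_1)$, and also from the pair $d_j(I_2),d_j(I_3)$. The first is the same for $A$ and $A'$, and the second is the same for $A'$ and $A''$. Thus, for most $j$,
\begin{equation}\label{same}
\tau_j(A)\in I_1\iff\tau_j(A'')\in I_1 .
\end{equation}
On the other hand, $I(\Pi;A,A'',Z)=I(\Pi;A|A'',Z)=o(N)$ by \eqref{small}. So $\Pi$ is flat given $(A,A'',Z)$. By Lemma~\ref{samp}, two distinct positions $\tau_j(A)$ and $\tau_j(A'')$ would violate \eqref{same} with conditional probability close to $4/9$. Hence $\tau_j(A)=\tau_j(A'')$ for most $j$.

Given $(\Pi,A_{I_1},Z)$, the array $A''$ is independent of $A$, and $A'$ is an independent copy of $A$. Two independent copies of $\tau_j(A)$ both agree with $\tau_j(A'')$ for most $j$. Therefore also $\tau_j(A')=\tau_j(A)$ for most $j$.

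\underline{\textit{Step (f): The functions.}} Put $\sigma_j=\tau_j(A'')$, a spread family. Except for a vanishing probability, when $\sigma_j\in I_1$ we have
\[
F(j)=d_j(I_1)=F'(j)=d_j\big(I_2\cup\{\sigma_j\}\big),
\]
where the last decoder is evaluated on $A'$. The last equality is \eqref{dict} for $A'$, since $I_2\cup\{\tau_j(A')\}$ has the law of $I$ conditioned on containing $\tau_j(A')$. This decoder reads $A'_{I_2}=A''_{I_2}$ and $A'(\sigma_j)=A(\sigma_j)$. It is thus a function $\varphi_j$ of $A(\sigma_j)$, determined by $(\Pi,A'',Z)$.

Repeat Steps (e) and (f) with the roles of the three parts rotated, independently given $(A,\Pi,Z)$. This covers $\sigma_j\in I_2$ and $\sigma_j\in I_3$. Let $Z'$ consist of $\Pi$ and the three arrays $A''$. By conditional independence and \eqref{small}, $I(A;Z'|Z)=o(N)$. \qed

\subsection{Optimal Codes Solve the Equations}

Order the links so that those of each word appear from left to right.

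\begin{lemma}\label{lex}
Consider a sequence of configurations with defect tending to $0$ and $\nu_\alpha\to x_\alpha$ for every $\alpha$.
\begin{itemize}
\item[(a)] If $x_\beta=1/3$ for all $\beta<\alpha$, then $x_\alpha\le1/3$.
\item[(b)] If $x_\alpha=1/3$ for all $\alpha$, then the machine halts.
\end{itemize}
\end{lemma}

\textbf{Proof:} We write $y\simeq y'$ if $y=ay'+b$, where the unit $a$ and the constant $b$ may depend on the cell and are determined by the side information. We prove (a) by induction, together with the following claim.

\emph{If $x_\beta=1/3$ for all $\beta\le\alpha$, there is a variable $Z_\alpha$ with $I(Z_\alpha;\omega_1|Z)=o(N)$, and a permutation $\pi_\alpha$ of $\Omega$ determined by $(Z,Z_\alpha)$, such that}
\begin{equation}\label{copy}
V_\alpha(i)\simeq U_\alpha(\pi_\alpha i)\quad\text{for most }i .
\end{equation}
The claim involves only $(\omega_1,Z,Z_\alpha)$. We may therefore take the variables $Z_\beta$ to be conditionally independent given $(\omega_1,Z)$, and the roots stay flat given $Z$ and all of them. A relation $\simeq$ in $G_\alpha$ holds separately in each of its two prime components.

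\underline{\textit{Step (a): Flatness.}} Let $\alpha=(e,s)$. By the claim for the earlier links, the first component of $U_\alpha$ is $\simeq$ a permuted copy of $R_e$ at most cells. Its second component is $T_s$. So $U_\alpha$ and the side information determine $(R_e,T_s)$ up to entropy $o(N)$, and $U_\alpha$ is flat given $Z$.

Since $I(\omega_1;\omega_2|Z)=o(N)$, the array $U_\alpha$ is flat given $(Z,\omega_2)$, and $B$ is flat given $(Z,\omega_1)$. Hence $F_\alpha$ and $A$ are flat given $Z$. Lemma~\ref{rigid} gives $x_\alpha\le1/3$.

Suppose that equality holds. Put $Z^+=(Z,Z')$, with $Z'$ from Lemma~\ref{rigid}. The statements just made remain true with $Z^+$ in place of $Z$, and for most $j$
\begin{equation}\label{rel}
U_\alpha(j)+D_\alpha(j)=\varphi_j\big(V(\sigma_j)+B(\sigma_j)\big).
\end{equation}
At this point $\sigma_j$ may be a position of any link $\beta$.

\underline{\textit{Step (b): The functions are affine.}} Draw $\tilde\omega_1$ independently from the law of $\omega_1$ given $(\omega_2,Z^+)$. Then
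\[
I(\omega_2;\omega_1,\tilde\omega_1|Z^+)\le2I(\omega_1;\omega_2|Z^+)=o(N),
\]
so $B$ is flat given $(Z^+,\omega_1,\tilde\omega_1)$. Subtract the two versions of \eqref{rel}. For most $j$,
\begin{equation}\label{diff}
\varphi_j\big(V(\sigma_j)+b\big)-\varphi_j\big(\tilde V(\sigma_j)+b\big)=U_\alpha(j)-\tilde U_\alpha(j)
\end{equation}
holds at $b=B(\sigma_j)$. By Lemma~\ref{samp} this value of $b$ is nearly uniform given everything else in \eqref{diff}. So for most $j$, \eqref{diff} holds for \emph{every} $b\in G_\beta$.

Also $U_\alpha$ is flat given $(Z^+,\omega_2,\tilde\omega_1)$. Thus, for most $j$, the right side of \eqref{diff} equals a fixed generator $g$ of $G_\alpha$ with probability close to $1/|G_\alpha|$, conditionally on $Z^+$. Since $\varphi_j$ is determined by $Z^+$, it follows that for most $j$ there is a $y\in G_\beta$ with
\[
\varphi_j(b+y)-\varphi_j(b)=g\quad\text{for all }b .
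\]
Iterating shows that $|G_\alpha|$ divides the order of $y$. Hence $\beta=\alpha$, the element $y$ generates $G_\alpha$, and $\varphi_j$ is an affine bijection.

Put $Z_\alpha=(Z',\omega_2)$, so that $I(Z_\alpha;\omega_1|Z)=o(N)$. Now \eqref{rel} reads $U_\alpha(j)\simeq V_\alpha(\sigma_j)$ for most $j$, where $\sigma_j$ is regarded as a cell. Because $U_\alpha$ is flat given $(Z,Z_\alpha)$, the image of $\sigma$ has expected size $N-o(N)$. So $\sigma$ agrees with a permutation for most $j$. Its inverse satisfies \eqref{copy}, which completes the induction.

\underline{\textit{Step (c): The equations.}} Suppose that all $x_\alpha$ equal $1/3$, and condition on $Z$ and all the $Z_\alpha$. If links $\alpha$ and $\beta$ have the same generator $s$, then for most $i$
\[
T_s(\pi_\alpha i)\simeq\hat T_s(i)\simeq T_s(\pi_\beta i).
\]
Roots at distinct cells are nearly independent and uniform by Lemma~\ref{samp}. So $\pi_\alpha i=\pi_\beta i$ for most $i$. Choose one such permutation as $\pi_s$. Following each word gives $C_e^w(i)\simeq R_e(wi)$ for most $i$.

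Consider a cell $i$ and the equations with $u_ei\ne v_ei$. Different equations use different roots. By Lemma~\ref{samp}, for most $i$, the conditional probability that $C_e^{u_e}(i)\ne C_e^{v_e}(i)$ for all these equations at once is at least $\prod_e(1-1/p_e)-o(1)$. When this happens, \eqref{con} and the monotonicity of $\Phi$ imply that $i$ is good. Goodness is determined by the side information, so most cells are good. By Lemma~\ref{sys}(b) the machine halts. \qed

\textbf{Proof of the Converse (part 2 of Proposition~\ref{red}):} Suppose that the machine does not halt. Let $\mc K$ be the set of limits of $(\nu_\alpha-\frac13)_\alpha$ along sequences of configurations with defect tending to $0$. It is nonempty and compact. By Lemma~\ref{lex}, every vector of $\mc K$ is nonzero and has a negative first nonzero coordinate. Convex combinations keep this property. So the convex hull of $\mc K$ is a compact set disjoint from the nonnegative orthant.

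By strict separation there are weights $w_\alpha\ge0$ and $\theta>0$ such that
\begin{equation}\label{sep}
\sum_\alpha w_\alpha y_\alpha\le-\theta\quad\text{for all }y\in\mc K .
\end{equation}
After scaling and a small perturbation, we may assume that $w_\alpha=\eta_\alpha^2(|G_\alpha|-1)$ with rational $\eta_\alpha\in(0,1]$.

If $\Cnc\ge c$ held for every channel on the list, we could apply Lemma~\ref{conf} with these $\eta_\alpha$ and $\epsilon\to0$. A subsequence would give a point $y\in\mc K$ with $\sum_\alpha w_\alpha y_\alpha\ge0$, contradicting \eqref{sep}. Hence $\Cnc<c$ for some channel on the list. \qed

\begin{remark}
Both individual messages are used in the converse, each to hide one table index from the other encoder. The proof therefore does not cover degraded message sets. For a strictly causal Encoder~2 without an individual message, the region is computable by \cite{ZPS12}. We do not settle the case in which Encoder~1 has no individual message, nor degraded message sets with two non-causal encoders.
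\end{remark}

\end{document}
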